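\documentclass[11pt,a4paper,oneside,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{fact}[lemma]{Fact}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{propx}[thmx]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\rk}{\operatorname{rank}_{\R}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}

\title[Clifford--Klein forms of finite volume]{On finite-volume quotients of reductive homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

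\begin{document}

\begin{abstract}
We consider a discrete subgroup $\Gamma$ of a simple Lie group $G$ acting properly discontinuously on $G/H$, where $H\neq G$ is a noncompact reductive subgroup. We prove that $\Gamma\backslash G/H$ has infinite volume if $H$ and its centralizer generate a group of full real rank. In particular, $\SL_n(\R)/\SL_m(\R)$ has no Clifford--Klein form of finite volume for any $n>m\geq2$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A basic question about a homogeneous space is whether it covers a manifold of finite volume. For Riemannian symmetric spaces it always does \cite{Borel}. When the point stabilizers are noncompact, the question is much harder; see the surveys \cite{Kob01,KY}.

Let $G$ be a connected noncompact simple real Lie group with finite center. By a \emph{reductive subgroup} we mean a closed connected subgroup $H$ preserved by a Cartan involution of $G$. A \emph{Clifford--Klein form} of $G/H$ is a quotient $\Gamma\backslash G/H$ by a discrete subgroup $\Gamma\leq G$ acting freely and properly discontinuously. It inherits a volume from the $G$-invariant measure on $G/H$. Kobayashi's \emph{existence problem} asks which spaces $G/H$ have a Clifford--Klein form that is compact or, more generally, of finite volume.

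The standard test case is $\SL_n(\R)/\SL_m(\R)$, with $n>m\geq 2$ and $\SL_m(\R)$ embedded as a diagonal block. This paper settles the finite-volume problem for these spaces, and for a large class containing them.

\subsection{State of the art}

If $\rk H=\rk G$, only finite groups act properly discontinuously on $G/H$. This is the Calabi--Markus phenomenon \cite{CM,Kob89}. In smaller rank, most of the known obstructions concern compact forms.

On the dynamical side, compact forms of $\SL_n(\R)/\SL_m(\R)$ were excluded by Zimmer \cite{Zimmer} and by Labourie, Mozes and Zimmer \cite{LMZ} when $n$ is large compared to $m$. Labourie and Zimmer \cite{LZ} extended this to $n\geq m+3$. These works use cocycle superrigidity for the centralizer of $H$. Benoist \cite{Benoist} treated odd $n=m+1$, and Shalom \cite{Shalom} treated $m=2$, $n\geq4$. Margulis \cite{Margulis} found an obstruction for subgroups $H$ along which matrix coefficients are integrable.

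On the topological side, Kobayashi \cite{Kob92} used cohomological dimension, and Benoist and Labourie \cite{BL} used symplectic geometry. Tholozan \cite{Tholozan} and Morita \cite{Morita} excluded compact forms for all even $m$. Recently, Kassel, Morita and Tholozan \cite{KMT} excluded them for all $n>m\geq2$, using the homotopy theory of sphere bundles.

Some of the dynamical arguments do not depend on compactness, but they reach only part of the range of $(n,m)$. The topological arguments, which cover the rest, need a compact quotient. To our knowledge, the finite-volume problem was open already for $\SL_4(\R)/\SL_3(\R)$.

\subsection{Main results}

We allow $\Gamma$ to have torsion throughout.

\begin{thmx}\label{thm:SL}
Let $\KK$ be $\R$, $\C$ or $\mathbb H$, and let $n>m\geq2$. If a discrete subgroup of $\SL_n(\KK)$ acts properly discontinuously on $\SL_n(\KK)/\SL_m(\KK)$, then the quotient has infinite volume.
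\end{thmx}

This contains the nonexistence of compact forms, of which it gives a proof that uses no topology. It is a special case of our second result.

\begin{thmx}\label{thm:main}
Let $G$ be a connected noncompact simple real Lie group with finite center. Let $H\neq G$ be a reductive subgroup such that
\begin{equation}\label{eq:rank}
\rk\bigl(H\cdot Z_G(H)\bigr)=\rk G .
\end{equation}
If a discrete subgroup of $G$ acts properly discontinuously on $G/H$ with a quotient of finite volume, then $H$ is compact.
\end{thmx}

Lattices give the converse, so Theorem \ref{thm:main} solves the existence problem for all pairs satisfying \eqref{eq:rank}. For example, the following spaces have no form of finite volume:
\begin{itemize}
\item $\Sp_{2n}(\KK)/\Sp_{2m}(\KK)$, for $n>m\geq1$ and $\KK=\R$ or $\C$;
\item $\SO_0(p+k,q+l)/\SO_0(p,q)$ and its unitary and quaternionic analogues, for $p\geq q\geq1$, $p+q\geq3$ and $k\geq l\geq1$;
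\item $G/H$, where $H$ is the derived group of the identity component of a proper Levi subgroup and is noncompact, such as $E_8(\C)/E_7(\C)$.
\end{itemize}

Condition \eqref{eq:rank} cannot be dropped, because lattices of $\operatorname{U}(n,1)$ act properly on $\SO_0(2n,2)/\SO_0(2n,1)$ with finite covolume \cite{Kulkarni}. We do not decide the existence problem for pairs that violate \eqref{eq:rank}.

\subsection{Outline of the proof}

Our proof resembles an argument of Diaf, Galiay and Hanounah \cite[Proposition C]{DGH}, whose conclusion we use in one case of Theorem \ref{thm:main}. They show that if a lattice of a Lie group acts properly discontinuously on a domain, then the stabilizers of its points have compact identity components. Finite volume forces returns by Poincar\'e recurrence, and properness limits the number of returns. Their argument does not need the ambient group to preserve the domain.

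We play the same two facts against each other, assuming only that $\Gamma\backslash G/H$ has finite volume. The group $G$ does not act on this quotient, so we use a random walk on $G/H$. We use a quantitative form of recurrence that goes back to Blichfeldt \cite{Blichfeldt}. This gives the following reduction. Here $\mu:G\to\fa^+$ is the Cartan projection, $2\rho$ is the sum of the positive restricted roots with multiplicities, and $\vol_H$ is a Haar measure on $H$.

\begin{propx}\label{prop:reduction}
Let $H\leq G$ be reductive, and let $\Gamma\leq G$ be a discrete subgroup acting properly discontinuously on $G/H$. Let $\ell\in\fa^*$ be dominant with $\langle\ell,2\rho-\ell\rangle>0$, and let $\tau:\fa\to[0,\infty)$ be $1$-Lipschitz. Suppose that the following hold for every sufficiently small $c>0$.
\begin{enumerate}
\item There is $C>0$ such that, for all $\lambda\in\fa^+$,
$$\vol_H\{h\in H:|\mu(h)-\lambda|\leq1\}\leq C\,e^{(\ell-c\tau)(\lambda)}.$$
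\item The series $\sum_{\gamma\in\Gamma}e^{(\ell-2\rho-c\tau)(\mu(\gamma))}$ converges.
\end{enumerate}
Then $\Gamma\backslash G/H$ has infinite volume.
\end{propx}

The second step produces $\ell$ and $\tau$.

\begin{propx}\label{prop:growth}
Let $H\neq G$ be a reductive subgroup that satisfies \eqref{eq:rank} and has noncompact semisimple part. For a suitable choice of $\fa^+$, there are $\ell$ and $\tau$ such that the hypotheses of Proposition \ref{prop:reduction} hold for every discrete $\Gamma\leq G$ acting properly discontinuously on $G/H$.
\end{propx}

Condition (2) comes from a packing argument. The translates of a compact subset of $G/H$ under $\Gamma$ have bounded overlap. By \eqref{eq:rank}, every element of $\fa$ splits into a part in $\fh$ and a part centralizing $\fh$. We may therefore test the packing against any Weyl conjugate of $\mu(\gamma)$, and we use the most favourable one.

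The closest earlier method is that of Margulis \cite{Margulis}. He bounds matrix coefficients uniformly over all representations without invariant vectors. We use instead a bound on the growth of $\Gamma$ that comes from its proper action, and this allows $H$ to be large. Estimating the overlap of a compact set with its translates in terms of roots is an idea of Benoist and Kobayashi \cite{BK}. The overall scheme resembles the linear programming bounds for packings \cite{CE}.

\subsection{Organization of the paper}

Section \ref{sec:recurrence} contains the recurrence argument and proves Proposition \ref{prop:reduction}. In Section \ref{sec:rank} we estimate the growth of $H$ and of $\Gamma$, prove Proposition \ref{prop:growth}, and deduce the two theorems.

\vspace{1mm}
\textbf{Use of AI:} This paper was written by an AI system.

\section{The recurrence argument}\label{sec:recurrence}

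This section proves Proposition \ref{prop:reduction}.

\subsection{Notation and volume estimates}

Let $\theta$ be a Cartan involution preserving $H$. Write $\fg=\fk\oplus\fp$ for the Cartan decomposition and $K$ for the maximal compact subgroup. Let $\fa\subset\fp$ be a maximal abelian subspace. We denote by $\Sigma$ the restricted roots, by $m_\alpha=\dim\fg_\alpha$ their multiplicities, and by $W$ the Weyl group. Norms and inner products come from the Killing form.

Fix a positive system $\Sigma^+$, with closed chamber $\fa^+$ and Iwasawa decomposition $G=K\exp(\fa)N$. For $Y\in\fa$, let $Y^+$ be the point of $WY$ in $\fa^+$. The map $Y\mapsto Y^+$ is $1$-Lipschitz. Define $\mu(g)\in\fa^+$ and $\sigma(g)\in\fa$ by
$$g\in Ke^{\mu(g)}K,\qquad g\in Ke^{\sigma(g)}N .$$
For $r>0$ and $\lambda\in\fa^+$, put
$$B_r=\{g\in G:|\mu(g)|\leq r\},\qquad S_r(\lambda)=\{g\in G:|\mu(g)-\lambda|\leq r\}.$$
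The sets $B_r$ are compact, symmetric and $K$-bi-invariant, and $B_rB_s\subset B_{r+s}$. We write $A\lesssim A'$ for $A\leq CA'$ with a constant $C$ that does not depend on the variables displayed, and $A\asymp A'$ if both $A\lesssim A'$ and $A'\lesssim A$.

We use the following classical facts. See \cite[Lemma 2.3]{Kassel} for (i), and \cite[Chapters I and IV]{Helgason} for the others.

\begin{fact}\label{fact}
\leavevmode
\begin{enumerate}
\item[(i)] For $g,u\in G$, both $|\mu(ug)-\mu(g)|$ and $|\mu(gu)-\mu(g)|$ are at most $|\mu(u)|$.
\item[(ii)] In the coordinates $g=ke^Yk'$, with $Y\in\fa^+$, Haar measure is proportional to
$$\prod_{\alpha\in\Sigma^+}\sinh(\alpha(Y))^{m_\alpha}\,dk\,dY\,dk'.$$
Hence $\vol S_r(\lambda)\asymp e^{2\rho(\lambda)}$ for each fixed $r\geq1$.
\item[(iii)] (Kostant) If $\ell\in\fa^*$ is dominant, then $\ell(\sigma(g))\leq\ell(\mu(g))$.
\item[(iv)] (Harish-Chandra) For $s\in\fa^*$, the function $g\mapsto\int_Ke^{(s-\rho)(\sigma(gk))}dk$ is an eigenfunction of the Laplacian of $G/K$, with eigenvalue $|s|^2-|\rho|^2$.
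\item[(v)] (Gelfand) Convolution of $K$-bi-invariant functions with compact support is commutative.
\end{enumerate}
\end{fact}

For $g,y\in G$, set
$$T_r(g,y)=(\mathbf 1_{B_r}*\delta_y*\mathbf 1_{B_r})(g)=\vol\{u\in B_r:\ g^{-1}uy\in B_r\}.$$

\begin{lemma}\label{lem:T}
Fix $r>0$. Then $T_r(g,y)\lesssim e^{-2\rho(\mu(g))}$, and $T_r(g,y)=0$ unless $|\mu(g)-\mu(y)|\leq2r$. Moreover,
$$T_5(g,y)\gtrsim e^{-2\rho(\mu(g))}\qquad\text{whenever }|\mu(g)-\mu(y)|\leq2 .$$
\end{lemma}

\begin{proof}
The function $T_r(\cdot,y)$ is $K$-bi-invariant and has integral $\vol(B_r)^2$. By Fact \ref{fact}(i), it vanishes outside $S_{2r}(\mu(y))$. We have $T_r(g,y)\leq T_{r+s}(gv,y)$ for $v\in B_s$. Applying this with $g$ and $gv$ in $\exp\fa^+$ gives
\begin{equation}\label{eq:compare}
T_r(g,y)\leq T_{r+s}(g',y)\qquad\text{if }|\mu(g)-\mu(g')|\leq s .
\end{equation}
Take $s=1$ and integrate over $g'\in S_1(\mu(g))$. We get
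$$T_r(g,y)\,\vol S_1(\mu(g))\leq\vol(B_{r+1})^2,$$
and the upper bound follows from Fact \ref{fact}(ii).

Now let $|\mu(g)-\mu(y)|\leq2$. By \eqref{eq:compare}, $T_1(g',y)\leq T_5(g,y)$ for all $g'\in S_2(\mu(y))$. Integrating over $g'$ gives $\vol(B_1)^2\leq T_5(g,y)\vol S_2(\mu(y))$, which yields the lower bound.
\end{proof}

\subsection{Dynamical results}

Put $X=G/H$. Both groups are unimodular, and we normalize the invariant measure on $X$ by
$$\int_G\varphi=\int_X\int_H\varphi(gh)\,dh\,d(gH).$$
If $\Gamma$ acts properly discontinuously on $X$, there is a Borel function $\chi\geq0$ with $\sum_\gamma\chi(\gamma x)=1$ for all $x$. The volume of $\Gamma\backslash X$ is $\int_X\chi$. For a free action, one may take for $\chi$ the indicator of a fundamental domain.

By a \emph{kernel} of radius $R$ we mean a continuous function $b\geq0$ on $G$ that has integral one, depends only on $|\mu(g)|$, and is supported in $B_R$. A kernel is symmetric and $K$-bi-invariant. Let $b_j$ be its $j$-th convolution power, and set
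$$\Phi_j(g)=\int_H(b_j*\delta_h*b_j)(g)\,dh=\int_H\int_Gb_j(u)\,b_j(g^{-1}uh)\,du\,dh .$$
The next lemma is the form of recurrence that we need.

\begin{lemma}\label{lem:recurrence}
If $\Gamma\backslash X$ has finite volume $V$, then $\sum_{\gamma\in\Gamma}\Phi_j(\gamma)\geq1/V$ for every kernel $b$ and every $j\geq1$.
\end{lemma}

\begin{proof}
Let $f(gH)=\int_Hb_j(gh)\,dh$. Then
$$\int_Xf=1,\qquad \Phi_j(\gamma)=\int_Xf(x)f(\gamma^{-1}x)\,dx .$$
Put $Pf(x)=\sum_\gamma f(\gamma^{-1}x)$. By unfolding, $\int_X\chi\,Pf=1$ and
$$\int_X\chi\,(Pf)^2=\int_Xf\,Pf=\sum_\gamma\Phi_j(\gamma).$$
The Cauchy--Schwarz inequality for the measure $\chi\,dx$ gives the claim.
\end{proof}

We will contradict this by dominating $\Phi_1$ with a function that decays under the random walk.

\begin{lemma}\label{lem:kernel}
Let $\ell\in\fa^*$ satisfy $\langle\ell,2\rho-\ell\rangle>0$. There are a kernel $b$ of radius $1/2$ and a number $\kappa\in(0,1)$ such that
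$$\int_Gb_j(u)\,e^{-\ell(\sigma(u))}\,du=\kappa^j\qquad\text{for all }j\geq1.$$
\end{lemma}

\begin{proof}
Let $\varphi(g)=\int_Ke^{-\ell(\sigma(gk))}dk$, viewed as a function on $G/K$, and let $o$ be the base point. Then $\varphi(o)=1$. By Fact \ref{fact}(iv),
$$\Delta\varphi(o)=|\rho-\ell|^2-|\rho|^2=-\langle\ell,2\rho-\ell\rangle<0 .$$
So the mean of $\varphi$ over every sufficiently small sphere centered at $o$ is less than $1$. For a kernel $b$ with small enough support, we obtain
$$\kappa:=\int_Gb(u)\,e^{-\ell(\sigma(u))}\,du=\int_Gb\,\varphi<1 .$$
If $v\in k\,e^{\sigma(v)}N$ with $k\in K$, then $\sigma(uv)=\sigma(uk)+\sigma(v)$. Since $b_j$ is right $K$-invariant, the formula follows by induction on $j$.
\end{proof}

\begin{lemma}\label{lem:decay}
Let $\ell$, $b$ and $\kappa$ be as in Lemma \ref{lem:kernel}, and assume that $\ell$ is dominant. Put $F(g)=e^{(\ell-2\rho)(\mu(g))}$ and $d=\dim\fa$. Then
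$$(b_j*F)(g)\lesssim j^d\kappa^jF(g)\qquad\text{for all }g\in G\text{ and }j\geq1 .$$
\end{lemma}

\begin{proof}
Let $\lambda=\mu(g)$ and $S=S_1(\lambda)$. By Fact \ref{fact}(i), right translation by an element of $B_1$ changes $F$ by a bounded factor. The same is then true of $b_j*F$, uniformly in $j$. As $b_j*F$ is $K$-bi-invariant, its value at $g$ is comparable to its mean over $S$. Fact \ref{fact}(ii) now gives
\begin{align*}
(b_j*F)(g)&\lesssim e^{-2\rho(\lambda)}\int_G\int_Gb_j(u)\,F(y)\,\mathbf 1_S(uy)\,dy\,du\\
&\lesssim e^{-2\rho(\lambda)}\int_Gb_j(u)\int_{\fa^+}e^{\ell(Y)}\,\mathbf 1_S(ue^Y)\,dY\,du .
\end{align*}
In the second line we wrote $y=ke^Yk'$, bounded the density by a multiple of $e^{2\rho(Y)}$, and absorbed $k$ into $u$.

Suppose that $b_j(u)\neq0$ and $ue^Y\in S$. Then $|Y-\lambda|\leq1+j/2$, so $Y$ is confined to a set of measure $\lesssim j^d$. Moreover $\sigma(ue^Y)=\sigma(u)+Y$, and Fact \ref{fact}(iii) gives
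$$\ell(Y)\leq\ell(\mu(ue^Y))-\ell(\sigma(u))\leq\ell(\lambda)+|\ell|-\ell(\sigma(u)).$$
Therefore
$$(b_j*F)(g)\lesssim j^d\,e^{(\ell-2\rho)(\lambda)}\int_Gb_j(u)\,e^{-\ell(\sigma(u))}\,du=j^d\kappa^jF(g).\qedhere$$
\end{proof}

\subsection{Proof of Proposition \ref{prop:reduction}}

\begin{proof}[Proof of Proposition \ref{prop:reduction}]
Take $b$, $\kappa$ and $F$ from Lemmas \ref{lem:kernel} and \ref{lem:decay}. Choose $c>0$ so small that (1) and (2) hold and $\kappa':=\kappa e^{c/2}<1$. Set
$$F_c(g)=F(g)\,e^{-c\tau(\mu(g))}.$$

We have $(b*\delta_h*b)(g)\leq\|b\|_\infty^2\,T_{1/2}(g,h)$. By Lemma \ref{lem:T} and condition (1),
$$\Phi_1(g)\lesssim e^{-2\rho(\mu(g))}\,\vol_H\{h:|\mu(h)-\mu(g)|\leq1\}\lesssim F_c(g).$$
Each function $b*\delta_h*b$ is $K$-bi-invariant with compact support. So Fact \ref{fact}(v) gives $\Phi_{j+1}=b_{2j}*\Phi_1$.

If $b_{2j}(u)\neq0$, then $\tau(\mu(u^{-1}g))\geq\tau(\mu(g))-j$. Together with Lemma \ref{lem:decay}, this yields
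$$\Phi_{j+1}(g)\lesssim(b_{2j}*F_c)(g)\leq e^{cj}\,e^{-c\tau(\mu(g))}\,(b_{2j}*F)(g)\lesssim j^d(\kappa')^{2j}F_c(g).$$
By condition (2), $F_c$ is summable over $\Gamma$. Hence $\sum_\gamma\Phi_{j+1}(\gamma)\to0$ as $j\to\infty$. By Lemma \ref{lem:recurrence}, the volume of $\Gamma\backslash X$ is infinite.
\end{proof}

\section{The full-rank case}\label{sec:rank}

Throughout this section, $H\neq G$ is a reductive subgroup satisfying \eqref{eq:rank}.

\subsection{The roots of $H$}

The sum of $\fh$ and its centralizer is a $\theta$-stable subalgebra of full real rank. We may therefore choose $\fa$ inside it. Then $\fa$ normalizes $\fh$, so
$$\fh=(\fh\cap\fg_0)\oplus\bigoplus_{\alpha\in\Sigma}(\fh\cap\fg_\alpha).$$
Put $n_\alpha=\dim(\fh\cap\fg_\alpha)$ and $\Sigma_H=\{\alpha\in\Sigma:n_\alpha\neq0\}$. Let $\fa_H=\fa\cap\fh$, and let $\fa_Z$ be its orthogonal complement in $\fa$.

If $E\in\fh\cap\fg_\alpha$ is nonzero, then $[E,\theta E]\in\fa_H$ is a nonzero multiple of the vector dual to $\alpha$. Thus every $\alpha\in\Sigma_H$ vanishes on $\fa_Z$ and is nonzero on $\fa_H$. It follows that $\exp\fa_Z$ centralizes $H$. It also follows that $\fa_H$ is maximal abelian in $\fh\cap\fp$, and that $\Sigma_H$ is the restricted root system of $H$, with multiplicities $n_\alpha$. The semisimple part of $H$ is noncompact exactly when $\Sigma_H\neq\varnothing$.

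Choose a positive system $\Sigma_H^+$, with closed chamber $\fa_H^+\subset\fa_H$, and define
$$\ell=\sum_{\alpha\in\Sigma_H^+}n_\alpha\,\alpha .$$
The reflection in a simple root $\beta$ of $\Sigma_H^+$ permutes the positive roots not proportional to $\beta$, and it preserves multiplicities. So $\langle\ell,\beta\rangle>0$, and hence $\langle\ell,\alpha\rangle>0$ for all $\alpha\in\Sigma_H^+$.

We now \emph{choose $\Sigma^+$ so that $\ell$ is dominant}. Then $\Sigma_H^+\subset\Sigma^+$. Let $W_\ell\leq W$ be the stabilizer of $\ell$, and set
$$\tau(Y)=\min_{w\in W_\ell}\operatorname{dist}(wY,\fa_H),\qquad Y\in\fa .$$
This function is $1$-Lipschitz and $W_\ell$-invariant, and it vanishes on $\fa_H$.

\begin{lemma}\label{lem:positive}
If $\Sigma_H\neq\varnothing$, then $\langle\ell,2\rho-\ell\rangle>0$.
\end{lemma}

\begin{proof}
We have
$$\langle\ell,2\rho-\ell\rangle=\sum_{\alpha\in\Sigma^+}(m_\alpha-n_\alpha)\langle\ell,\alpha\rangle,$$
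and every term is nonnegative. Suppose that the sum is zero. Since $\fh$ is $\theta$-stable, it then contains $\fg_\alpha$ whenever $\langle\ell,\alpha\rangle\neq0$. The subalgebra generated by these root spaces is normalized by $\fg_0$ and by every root space, so it is an ideal. It is nonzero because $\ell\neq0$. As $\fg$ is simple, $\fh=\fg$, a contradiction.
\end{proof}

\subsection{Growth of $H$ and of $\Gamma$}

In this subsection we assume that $\Sigma_H\neq\varnothing$. Put $K_H=K\cap H$. Fact \ref{fact}(ii) also holds for $H=K_H\exp(\fa_H^+)K_H$, with $n_\alpha$ in place of $m_\alpha$ and $\ell$ in place of $2\rho$.

\begin{lemma}\label{lem:H}
There is $c_0>0$ such that, for all $\lambda\in\fa^+$,
$$\vol_H\{h\in H:|\mu(h)-\lambda|\leq1\}\lesssim e^{(\ell-c_0\tau)(\lambda)}.$$
\end{lemma}

\begin{proof}
Let $c_0$ be the smallest nonzero value of $\langle\ell,\alpha\rangle/|\alpha|$ over the simple roots $\alpha$ of $\Sigma^+$. We claim that
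\begin{equation}\label{eq:monotone}
\ell(Y)\leq(\ell-c_0\tau)(Y^+)\qquad\text{for all }Y\in\fa_H .
\end{equation}
One passes from $Y$ to $Y^+$ in finitely many steps $U\mapsto s_\alpha U$, where $\alpha$ is simple and $\alpha(U)<0$. If $\langle\ell,\alpha\rangle=0$, then $s_\alpha\in W_\ell$, and the step changes neither $\ell$ nor $\tau$. Otherwise
$$\ell(s_\alpha U)-\ell(U)=\frac{\langle\ell,\alpha\rangle}{|\alpha|}\,|s_\alpha U-U|\geq c_0\bigl(\tau(s_\alpha U)-\tau(U)\bigr).$$
So $\ell-c_0\tau$ never decreases. Since $\tau(Y)=0$, this proves \eqref{eq:monotone}.

If $h\in K_He^YK_H$, then $\mu(h)=Y^+$. The volume in the statement is thus at most a constant times the integral of $e^{\ell(Y)}$ over
$$\{Y\in\fa_H^+:|Y^+-\lambda|\leq1\}.$$
This set is covered by $|W|$ unit balls. By \eqref{eq:monotone}, the integrand is $\lesssim e^{(\ell-c_0\tau)(\lambda)}$ on it.
\end{proof}

We turn to the packing argument. Let $\pi_Z:\fa\to\fa_Z$ be the orthogonal projection.

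\begin{lemma}\label{lem:packing}
Let $\Gamma\leq G$ be discrete and act properly discontinuously on $X$. For $w\in W_\ell$ and $Z\in\fa_Z$, put
$$\Gamma(w,Z)=\{\gamma\in\Gamma:|\pi_Z(w\mu(\gamma))-Z|\leq1\}.$$
Then $\sum_{\gamma\in\Gamma(w,Z)}e^{(\ell-2\rho)(\mu(\gamma))}$ is bounded independently of $w$ and $Z$.
\end{lemma}

\begin{proof}
Define $f(gH)=\vol_H\{h:gh\in B_5\}$. This function is bounded by $\vol_H(H\cap B_{10})$ and is supported in a compact set $\mathcal C\subset X$. Only finitely many $\gamma$ satisfy $\gamma\mathcal C\cap\mathcal C\neq\varnothing$. Hence there is a constant $M$ with $\sum_\gamma f(\gamma^{-1}x)\leq M$ for every $x\in X$. By Fubini's theorem,
\begin{equation}\label{eq:packing}
\sum_{\gamma\in\Gamma}\int_HT_5(\gamma,e^Zh)\,dh=\int_{B_5}\sum_{\gamma\in\Gamma}f(\gamma^{-1}ue^ZH)\,du\leq M\vol(B_5).
\end{equation}

Let $\gamma\in\Gamma(w,Z)$. Write $w\mu(\gamma)=Y+Z'$, with $Y\in\fa_H$, $Z'\in\fa_Z$ and $|Z'-Z|\leq1$. Consider the set
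$$\mathcal H=\{ke^{Y'}k':\ k,k'\in K_H,\ Y'\in\fa_H,\ |Y'-Y|\leq1\}\subset H .$$
It does not change if we replace $Y$ by its conjugate in $\fa_H^+$ under the Weyl group of $H$. This replacement can only increase $\ell(Y)$. So $\vol_H(\mathcal H)\gtrsim e^{\ell(Y)}$. Since $\ell$ vanishes on $\fa_Z$ and is fixed by $w$, we have $\ell(Y)=\ell(\mu(\gamma))$.

Let $h=ke^{Y'}k'\in\mathcal H$. As $e^Z$ centralizes $H$, we have $\mu(e^Zh)=(Y'+Z)^+$. Therefore
$$|\mu(e^Zh)-\mu(\gamma)|\leq|Y'+Z-w\mu(\gamma)|\leq2 .$$
The lower bound of Lemma \ref{lem:T} now gives
$$\int_HT_5(\gamma,e^Zh)\,dh\gtrsim e^{-2\rho(\mu(\gamma))}\vol_H(\mathcal H)\gtrsim e^{(\ell-2\rho)(\mu(\gamma))}.$$
Summing over $\Gamma(w,Z)$ and using \eqref{eq:packing} proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:growth}]
The form $\ell$ is dominant, and $\langle\ell,2\rho-\ell\rangle>0$ by Lemma \ref{lem:positive}. Since $\tau\geq0$, Lemma \ref{lem:H} gives condition (1) for all $c\leq c_0$.

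For condition (2), choose a lattice $\Lambda\subset\fa_Z$ that comes within distance $1$ of every point of $\fa_Z$. Given $\gamma$, choose $w\in W_\ell$ with $\tau(\mu(\gamma))=|\pi_Z(w\mu(\gamma))|$, and then $Z\in\Lambda$ with $\gamma\in\Gamma(w,Z)$. We have $\tau(\mu(\gamma))\geq|Z|-1$. By Lemma \ref{lem:packing}, for every $c>0$,
$$\sum_{\gamma\in\Gamma}e^{(\ell-2\rho-c\tau)(\mu(\gamma))}\lesssim\sum_{w\in W_\ell}\sum_{Z\in\Lambda}e^{-c(|Z|-1)}<\infty.\qedhere$$
\end{proof}

\subsection{Proof of Theorems \ref{thm:SL} and \ref{thm:main}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $H$ is noncompact and that $\Gamma\backslash X$ has finite volume. If $\Sigma_H\neq\varnothing$, this contradicts Propositions \ref{prop:reduction} and \ref{prop:growth}.

It remains to treat the case $\Sigma_H=\varnothing$. Then $H=K_H\times\exp\fa_H$, with $\fa_H\neq0$.

Assume first that $\rk G=1$. Then $G=KHK$, so the compact set $KH/H$ meets all of its translates, and $\Gamma$ is finite. Thus $G/H$ has finite invariant volume. By the Borel density theorem, $\fh$ is an ideal of $\fg$. This is impossible, since $0\neq\fh\neq\fg$.

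Assume now that $\rk G\geq2$. Here we follow Margulis \cite{Margulis}. A lattice of $G$ cannot act properly discontinuously on $G/H$, because $H$ is connected and noncompact \cite[Proposition C]{DGH}. So $\Gamma$ is not a lattice, and the representation $\pi$ of $G$ on $L^2(\Gamma\backslash G)$ has no nonzero invariant vector. By the uniform decay of matrix coefficients in higher rank \cite{Cowling,Oh}, there is $\varepsilon>0$ such that
$$|\langle\pi(g)v,v\rangle|\lesssim e^{-\varepsilon|\mu(g)|}\,\|v\|^2$$
for all $g\in G$ and all $K$-fixed vectors $v$.

Let $b$ be any kernel, and put $v_j(\Gamma g)=\sum_\gamma b_j(\gamma g)$. This is a $K$-fixed vector. By unfolding,
$$\sum_{\gamma\in\Gamma}\Phi_j(\gamma)=\int_H\langle\pi(h)v_j,v_j\rangle\,dh\lesssim\|v_j\|^2\int_{\fa_H}e^{-\varepsilon|Y|}\,dY\lesssim\|v_j\|^2 .$$
On the other hand,
$$\|v_{j+1}\|^2=\int_Gb_{2j}(g)\,\langle\pi(g)v_1,v_1\rangle\,dg .$$
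The coefficient on the right tends to $0$ at infinity. Since $G$ is noncompact, the mass that $b_{2j}$ gives to any compact set tends to $0$. Hence $\|v_j\|\to0$, which contradicts Lemma \ref{lem:recurrence}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:SL}]
The group $G=\SL_n(\KK)$ is connected and simple, with finite center and real rank $n-1$. The subgroup $H=\SL_m(\KK)$ is reductive, proper and noncompact. Every positive diagonal matrix in $G$ is the product of an element of $H$ and a diagonal matrix whose first $m$ entries are equal. The second factor centralizes $H$. So \eqref{eq:rank} holds, and Theorem \ref{thm:main} applies.
\end{proof}

\end{document}
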